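\documentclass{amsart}
\usepackage{a4wide,enumerate,amssymb,amsmath,amsthm}

\newtheorem{thme}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\claim}[2]{\medskip\noindent\underline{Claim #1}: \emph{#2}\par\medskip\noindent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}

\begin{document}

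\title{Is every divisible birational transformation algebraic?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in characteristic zero, a birational transformation with roots of arbitrarily large order is algebraic. This was known for surfaces; we prove it in every dimension. It follows that the algebraic elements of $\Bir(X)$, and of $\Aut(X)$ for $X$ affine, are exactly those with a divisible power, so that they are preserved by all abstract homomorphisms. We also deduce that in any abstract birational action of a compact group, every element acts algebraically.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Andr\'e Weil~\cite{Weil}, a birational transformation $f$ of a variety $X$ whose iterates have bounded degree belongs to an algebraic group acting biregularly on some model of $X$. Such a transformation is called \textbf{algebraic}. In characteristic zero, connected commutative algebraic groups are divisible, so some power of $f$ has roots of all orders. This last property involves only the abstract group $\Bir(X)$, and one may ask for a converse.

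\begin{question}
Let $f\in\Bir(X)$ have roots of arbitrarily large order. Is $f$ algebraic?
\end{question}

An element $f$ of a group is \textbf{$n$-divisible} if $f=g^n$ for some $g$, and \textbf{divisible} if this holds for all $n\geq1$. We call it \textbf{highly divisible} if this holds for infinitely many $n$. The roots are not required to commute with one another.

The Question arises when one tries to recover a variety from its group of transformations. Liendo, Regeta and Urech~\cite[\S3]{LRU} proved that divisible birational transformations of complex surfaces are algebraic. They deduced that abstract homomorphisms between automorphism groups of normal affine surfaces preserve algebraic elements. In higher dimension, Lonjou and Urech~\cite{LU} showed that a divisible transformation is conjugate to a pseudo-automorphism of a variety that need not be complete; this gives no information on automorphisms of affine varieties. It is also known that abstract isomorphisms between groups of birational transformations preserve \emph{unipotent} elements (see~\cite[\S2]{CERUS}, which builds on~\cite{RUS2}). To our knowledge, the Question was open even for polynomial automorphisms of $\mathbb A^3$.

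We answer it for all varieties over an algebraically closed field $k$ of characteristic zero. The first step is to find directions in which the degree does not grow.

\begin{thme}\label{1}
Let $X$ be a uniruled variety and let $f\in\Bir(X)$ be highly divisible. Then there is a rational fibration of $X$ with rationally connected fibres of positive dimension, invariant under the centralizer of $f$, along whose fibres the iterates of $f$ have bounded degree.
\end{thme}

Our main result is the following.

\begin{thme}\label{2}
Let $X$ be any variety. Then every highly divisible element of $\Bir(X)$ is algebraic.
\end{thme}

For example, a transformation that is conjugate to its $n$-th power for some $n\geq2$ is algebraic. An automorphism of an affine variety $X$ is called algebraic if it lies in an algebraic group acting regularly on $X$. Theorem~\ref{2} yields the following extension of the results of~\cite{LRU} quoted above.

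\begin{thme}\label{3}
Let $\mathcal G$ and $\mathcal G'$ be groups of the form $\Bir(X)$, or $\Aut(X)$ with $X$ affine. Then:
\begin{enumerate}[(1)]
\item An element of $\mathcal G$ is algebraic if and only if one of its positive powers is divisible in $\mathcal G$.
\item Every abstract homomorphism $\mathcal G\to\mathcal G'$ maps algebraic elements to algebraic elements.
\end{enumerate}
\end{thme}

Lastly, we turn to compact groups.

\begin{thme}\label{4}
Let $G$ be a compact Hausdorff group and let $\rho\colon G\to\Bir(X)$ be an abstract homomorphism. Then every element of $\rho(G)$ is algebraic.
\end{thme}

The whole image need not have bounded degree. Indeed, the circle maps abstractly onto the group of all transformations $(x,y)\mapsto(x,y+p(x))$ with $p\in\mathbb C[x]$.

Theorem~\ref{4} is modelled on a theorem of Caprace and Marquis~\cite[Theorem~2.5]{CM}: in any abstract action of a compact group on a CAT(0) cell complex with finitely many shapes, all elements are elliptic. Our strategy is theirs. The translation length of an $n$-th root is $n$ times smaller than that of the element, while positive translation lengths cannot be arbitrarily small~\cite{Bri}; so divisibility forces ellipticity. We have no single complex whose elliptic elements are the algebraic transformations. We therefore run the argument in several places: on the set of divisorial valuations, on class groups, on minimal models, and on the Bruhat--Tits buildings attached to an invariant fibration. The work consists in finding, each time, a discreteness statement that is uniform in the root, and in showing that these obstructions account for all degree growth. For minimal models, uniformity comes from Birkar's boundedness theorems~\cite{B1,B2,B3}. Other borrowed ideas are credited where they are used.

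\subsection*{General conventions}
Varieties are irreducible. We put $\KK=k(X)$ and view birational transformations as automorphisms of $\KK$. A field $k\subseteq L\subseteq\KK$ is \textbf{closed} if it is algebraically closed in $\KK$. A \textbf{model} of $\KK/L$ is a normal projective $L$-variety $Y$ with function field $\KK$. Its set of prime divisors $\Div(Y)$ is regarded as a set of valuations. We say that $\KK/L$ is rationally connected, or uniruled, if $Y_{\bar L}$ is. Among the closed fields $L'\supseteq L$ with $\KK/L'$ rationally connected there is a smallest one, the \textbf{MRC field} of $\KK/L$, and for it $L'/L$ is not uniruled (\cite[IV.5]{Kol}, \cite{GHS}).

Boundaries have rational coefficients, and $a(E,X,B)$ denotes the log discrepancy. We use the results of~\cite{BCHM} freely. Results stated over $\mathbb C$ are applied through the Lefschetz principle.

When $f$ is highly divisible, we fix elements $g_n$ with $g_n^n=f$ for infinitely many $n$, and call them \textbf{the roots}. To \textbf{pass to a power} is to replace $f$ and all the $g_n$ by $f^e$ and $g_n^e$, for a single $e\geq1$.

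\section{Proof of Theorem 1}

\subsection{Heuristic sketch}
Let $g$ be a root of large order. Averaging an ample divisor under the powers of $g$ gives a divisor $N$ that $g$ barely moves. We rescale $N$ so that $K+N$ is just pseudo-effective, and consider a Mori fibration for it. Either its translates under $g$ have a common factor, and we pass to smaller fibres, or their fibres connect the variety. In the second case the minimal model of $K+N$ has bounded Picard number, which forces $g$ to be a pseudo-automorphism of a projective model. Divisibility in a class group then bounds the degrees of $f$ on that model. The resulting fibration depends on $g$; intersecting all such fibrations gives a canonical one.

\subsection{Heights}
Let $L$ be closed, and fix a model of $\KK/L$ with a very ample divisor $H$. The \textbf{height} $h_L(\varphi)$ of $\varphi\in\KK$ is the $H$-degree of its polar divisor. It vanishes on $L$, is invariant under inversion, and is subadditive for sums and products. Another choice of model or of $H$ changes it by a bounded factor. If $L\subseteq L'$, then $h_{L'}\leq c\,h_L$ for some constant $c$. For elements of an intermediate field, the height computed in $\KK$ is at most a constant times the height computed in that field.

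We say that $f$ is \textbf{bounded over $L$} if $f(L)=L$ and $\sup_{m\in\ZZ}h_L(f^m\varphi)<\infty$ for all $\varphi\in\KK$. It suffices to check the bound on generators of $\KK/L$, or for a power of $f$. This is the meaning of bounded degree along the fibres in Theorem~\ref{1}, and $f$ is algebraic exactly when it is bounded over $k$. In that case the closure of $\langle f\rangle$ has a canonical structure of algebraic group (\cite{Weil}, \cite{RUS1}).

The next lemma is a geometric counterpart of Chatzidakis's results on intersections in difference fields~\cite{Cha}. We give a direct proof.

\begin{lemma}\label{intersection}
If $f$ is bounded over $L_1,\dots,L_s$, then it is bounded over $L=\bigcap_iL_i$.
\end{lemma}
\begin{proof}
We may assume that $\KK/L$ has transcendence degree $d\geq1$. Choose a transcendence basis of each $\KK/L_i$, and let $\partial_1,\dots,\partial_q$ be all the associated partial derivatives. Their common kernel is $L$. The kernel $M_j$ of $\partial_j$ is closed and contains some $L_i$, and $\KK/M_j$ has transcendence degree one. Choose a smooth model $Y$ of $\KK/L$ with a morphism onto a model of each $M_j/L$, with generic fibre $C_j$. Choose a very ample effective divisor $H$ such that each $\partial_j$ is a section of $T_Y(H)$.

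Fix $\varphi\in\KK$, and let $D$ be the sum of $H$ and the polar divisor of $f^m\varphi$. Then $D\cdot C_j\leq c$ for an integer $c$ independent of $m$. The spaces $V(l)=H^0(Y,lD)\subset\KK$ satisfy $\partial_jV(l)\subseteq V(l+2)$. A \emph{monomial of type} $(j_1,\dots,j_p)$ is an operator $\partial_{j_1}^{a_1}\cdots\partial_{j_p}^{a_p}$.

\claim{1}{There is a type whose monomials span $\Hom_L(V,\KK)$ over $\KK$, for every finite-dimensional $L$-subspace $V\subset\KK$.}
To a type, associate the kernel $I$ of the ring homomorphism
$$\KK\otimes_L\KK\to\KK[[t_1,\dots,t_p]],\qquad a\otimes b\mapsto a\cdot e^{t_1\partial_{j_1}}\cdots e^{t_p\partial_{j_p}}(b).$$
It is a prime ideal in a ring of finite Krull dimension, so we may choose the type with $I$ minimal. Appending $j$ to the type replaces $I$ by the set of $x$ with $(1\otimes\partial_j)^ax\in I$ for all $a\geq 0$. Hence $I$ is stable under all $1\otimes\partial_j$. Suppose that $I\neq0$, and take a nonzero $\sum a_i\otimes b_i\in I$ of minimal length, with $b_1=1$. Applying $1\otimes\partial_j$ shows that all $b_i$ lie in $L$. The element is then a unit, which is absurd. So $I=0$, and the claim follows by duality.

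\claim{2}{On $V(l)$, every monomial of this type is a $\KK$-linear combination of monomials of order at most $c'l$, with $c'$ independent of $m$ and $l\geq1$.}
The $M_j$-span of $V(l)$ has dimension at most $cl+1$, and $\partial_j$ is $M_j$-linear. So on $V(l)$ every power of $\partial_j$ is a $\KK$-linear combination of $1,\partial_j,\dots,\partial_j^{cl}$. Rewrite the last factor of a monomial in this way, and move the coefficients to the left by the Leibniz rule; this preserves the type. The last factor now maps $V(l)$ into $V(l+2cl)$. Repeating with the preceding factors, from right to left, proves the claim.

\medskip
Differential operators of $\KK/L$ of order at most $c'l$ form a $\KK$-space of dimension $\binom{c'l+d}{d}$. This number therefore bounds $\dim V(l)$, so the volume of $D$ is at most $c'^d$. If $M$ is the moving part of the pencil $f^m\varphi$ on a resolution of its base locus, this volume is at least $(M+H)^d\geq M\cdot H^{d-1}=h_L(f^m\varphi)$.
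\end{proof}

\subsection{Lattices and valuations}

\begin{lemma}\label{lattice}
For each $r$ there is an $e\geq1$ such that $A^e=1$ whenever $A\in\GL_r(\ZZ)$ is highly divisible or has finite order.
\end{lemma}
\begin{proof}
Choose $e$ divisible by the order of every root of unity of degree at most $r$ over $\QQ$. This settles the case of finite order. If $A=B^n$, the eigenvalues of $B$ have modulus at most $\|A\|^{1/n}$. Only finitely many monic integer polynomials of degree $r$ have all their roots in the disc of radius $2$. So for large $n$ the eigenvalues of $B$ have modulus at most $1$, and $B^e$ is unipotent by Kronecker's theorem. Then $r!\log A^e=n\cdot r!\log B^e$ is an integer matrix divisible by arbitrarily large $n$. Hence it vanishes.
\end{proof}

Two sets are \textbf{commensurate} if their symmetric difference is finite. The following argument is that of~\cite{LU}; see also~\cite{Cor}.

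\begin{lemma}\label{valuations}
Let $X$ be normal and projective, and let $f$ be highly divisible. Then there is an $f$-invariant set $S$ of divisorial valuations commensurate with $\Div(X)$. The set $S_\infty$ of its elements with infinite $f$-orbit is invariant under the centralizer of $f$.
\end{lemma}
\begin{proof}
Put $\Delta=\Div(X)$. For $\gamma\in\Bir(X)$, the sets $\gamma\Delta$ and $\Delta$ are commensurate. So all but finitely many $\gamma$-orbits are contained in $\Delta$ or disjoint from it, and each infinite orbit is, towards either of its ends, eventually inside or eventually outside $\Delta$. The translation length $\ell(\gamma)=\lim_m|\gamma^m\Delta\mathbin{\triangle}\Delta|/m$ is thus the number of infinite orbits whose two ends behave differently. It is an integer and $\ell(f)=n\ell(g_n)$, so $\ell(f)=0$. Let $S$ be the union of the finite $f$-orbits contained in $\Delta$ and of the infinite ones contained in $\Delta$ up to a finite set. The centralizer of $f$ permutes the latter orbits.
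\end{proof}

\subsection{Divisors of minimal models}
In this subsection and the next, the ground field is any algebraically closed field of characteristic zero. By a \textbf{b-divisor} $N$ we mean a $\QQ$-divisor on a smooth projective model $W$, identified with its pullbacks to higher models. We write $N\leq N'$ if $N'-N$ is $\QQ$-linearly equivalent to an effective divisor.

Suppose that $N$ is nef and $K_W+N$ is pseudo-effective. Let $\SSS(N)$ be the set of prime divisors of $W$ that do not occur in the negative part of the divisorial Zariski decomposition of $K_W+N$ (see~\cite[Ch.~III]{Nak}). For $N=0$, the models below are the quasi-minimal models of~\cite{PS}.

\begin{lemma}\label{S}
\begin{enumerate}[(i)]
\item The set $\SSS(N)$ does not depend on $W$.
\item If $N'-N$ is nef, then $\SSS(N)\subseteq\SSS(N')$.
\item There is a birational contraction of $W$ to a $\QQ$-factorial projective variety $Y(N)$ with $\Div Y(N)=\SSS(N)$. If $(W,B)$ is klt with $B\sim_\QQ N$ big, one may take any minimal model of $(W,B)$.
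\end{enumerate}
\end{lemma}
\begin{proof}
On a higher smooth model, $K+N$ is the pullback of $K_W+N$ plus an effective divisor whose support consists of all exceptional divisors. This gives (i). Adding a nef divisor can only decrease the negative part, which gives (ii). A minimal model contracts exactly the components of the negative part, whence the second half of (iii). For $H$ ample and $s>0$ small, $K_W+N+sH$ and $K_W+N$ have negative parts with the same support. So the first half follows from the second.
\end{proof}

\subsection{Nearly Calabi--Yau pairs}
We collect the results of Birkar that we need.

\begin{prop}\label{Birkar}
Fix $d$, $r$ and $\eps>0$. There are $t,\delta>0$ such that the following holds for projective $\eps$-lc pairs $(X,B)$ of dimension $d$.
\begin{enumerate}[(i)]
\item Let $A$ be very ample with $A^d\leq r$, and let $M\geq0$ be $\QQ$-Cartier. If $A-B$ and $A-M$ are pseudo-effective, then $(X,B+tM)$ is log canonical.
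\end{enumerate}
Assume now that $p\colon X\to Z$ is a contraction, that $-K_X$ is big over $Z$, and that $K_X+B\sim_\QQ p^*D$.
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item Suppose that $Z$ has a very ample divisor $A$ with $A^{\dim Z}\leq r$ and $A-D$ ample. Then $X$, together with any reduced divisor $G$ such that $B-\frac12G$ is effective, lies in a bounded family.
\item There is a $\delta$-lc pair $(Z,\Delta)$ with $K_Z+\Delta\sim_\QQ D$ such that $a(E,X,B)\geq m\cdot a(P,Z,\Delta)$ whenever $\ord_E$ restricts to $m\ord_P$ on the function field of $Z$. If $B$ is big, so is $\Delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) is~\cite[Theorem~1.8]{B1}, and (ii) is~\cite[Theorems~1.2 and~1.3]{B2}. In the canonical bundle formula for $p$, the discriminant has coefficient $1-\inf_E a(E,X,B)/m$ along $P$. By~\cite[Theorem~1.1]{B3}, these coefficients are at most $1-2\delta$ for a suitable $\delta$. The moduli part is nef and good on a high model of $Z$ \cite[Theorem~3.3]{Amb}, so it has effective representatives with arbitrarily small singularities. Adding one to the discriminant gives $\Delta$, as in~\cite[Theorem~4.1]{Amb}. If $B$ is big, then $B-p^*H$ is $\QQ$-linearly equivalent to a klt boundary for a small ample $H$. The formula for that boundary shows that $\Delta-H$ is pseudo-effective.
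\end{proof}

If $A$ is very ample and $D$ is effective, a generic projection shows that $D\leq(\deg_AD)A$, where $\deg_AD=D\cdot A^{\dim X-1}$.

\begin{lemma}\label{perturb}
Given $d,r,\eps$, there is an $s>0$ with the following property. Let $(X,B)$ be a projective $\QQ$-factorial $\eps$-lc pair of dimension at most $d$, and let $A$ be very ample with $A^{\dim X}\leq r$. Suppose that $D=K_X+B\geq0$ up to $\QQ$-linear equivalence, and that $\deg_AD\leq s$. Then $\deg_AB$ is bounded, $(X,(1+s)B)$ is $\eps/2$-lc, and $(2d+1)A-D$ is ample.
\end{lemma}
\begin{proof}
Adjunction on a curve section bounds $\deg_A(-K_X)$ from above, hence also $\deg_AB$. By Proposition~\ref{Birkar}(i) and convexity, there is a uniform rational $u\in(0,1)$ such that $(X,B+uM)$ is $\eps/2$-lc for $M=B$ and for every effective $M\leq A$. Take $s=u/2$. There is an effective $M\sim_\QQ A-(2/u)D$, and then $K_X+B+uM\sim_\QQ uA-D$. By the cone theorem, this divisor becomes nef after adding $2dA$.
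\end{proof}

A \textbf{test family} on a normal projective variety $X$ is an irreducible covering family of nonconstant morphisms $C\to X$ from smooth projective curves, such that:
\begin{enumerate}[(T1)]
\item a general member avoids any given closed subset of codimension at least $2$;
\item if $\psi\colon X\rat Z$ is dominant, $Z$ is smooth and projective, and $\psi$ does not contract the general member $C$, then $K_Z\cdot\psi_*C\leq-1$.
\end{enumerate}
Taking for $Z$ a resolution of $X$, we get $K_X\cdot C\leq-1$. A test family lifts to a test family on any higher model.

\begin{lemma}\label{test}
For each $d$ there is a constant $b$ with the following property. Let $W\to Z_0$ be a contraction of projective varieties with $\dim Z_0<\dim W\leq d$, where $W$ is $\frac12$-lc and $-K_W$ is ample over $Z_0$. Then $W$ has a test family of curves $C$ lying in the fibres, with $-K_W\cdot C\leq b$, such that every rational function not coming from $Z_0$ is nonconstant on a general $C$.
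\end{lemma}
\begin{proof}
Let $\Phi$ be a small $\QQ$-factorialization of the geometric generic fibre. It is a $\frac12$-lc weak Fano variety, so by~\cite[Theorem~1.1]{B1} it has a very ample divisor $H$ with $-K_\Phi\cdot H^{\dim\Phi-1}$ bounded. We spread out the family of complete intersection curves of $|H|$. Only (T2) needs a proof.

The tangent sheaf of a $\QQ$-factorial klt weak Fano variety is generically ample (\cite[Proposition~3.6]{LL}, after~\cite{Ou}). So its nonzero torsion-free quotients have positive $H$-degree. Hence the image $\mathcal Q$ of $T_\Phi|_C$ in $\psi^*T_Z|_C$ has degree at least $1$. As $\psi$ is dominant, the trivial normal bundle of the fibre generically generates $\psi^*T_Z|_C/\mathcal Q$. This quotient therefore has nonnegative degree.
\end{proof}

A pair $(X,B)$ is \textbf{$\eta$-flat} if $K_X+B$ is pseudo-effective and every nonconstant rational function is nonconstant on the general member $C$ of some test family with $(K_X+B)\cdot C\leq\eta$. The next proof adapts the induction along Fano fibrations used in~\cite{B3} for rationally connected Calabi--Yau pairs.

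\begin{prop}\label{flat}
Given $d$ and $\eps>0$, there are $\eta_0,\eps',r>0$ with the following property. Let $(X,B)$ be a projective $\QQ$-factorial $\eps$-lc pair of dimension at most $d$, with $B$ big, which is $\eta$-flat for some $\eta\leq\eta_0$. Then there are a birational contraction $X\rat X'$ to a $\QQ$-factorial projective variety and a very ample divisor $A$ on $X'$ such that, with $B'$ the pushforward of $B$,
$$(X',B')\text{ is $\eps'$-lc},\qquad A^{\dim X}\leq r,\qquad\deg_A(K_{X'}+B')\leq r\eta.$$
\end{prop}
\begin{proof}
We argue by induction on the dimension, the case of a point being trivial. All constants below depend only on $d$ and $\eps$, and $\eta_0$ is decreased as needed.

Let $t\leq1$ be the least number such that $K_X+tB$ is pseudo-effective. On a test curve with $(K_X+B)\cdot C\leq\eta$ we have
$$0\leq t(K_X+B)\cdot C+(1-t)K_X\cdot C\leq\eta-(1-t).$$
So $1-t\leq\eta$. By~\cite{BCHM}, $t$ is rational and $K_X+tB$ is $\QQ$-linearly equivalent to an effective divisor; it is not big. Let $X\rat Z^+$ be its Iitaka fibration. We choose $Z^+$ smooth, and high enough that no prime divisor of $X$ is mapped into a subset of codimension at least $2$.

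Let $\pi\colon Y\to X$ be a log resolution of $(X,B)$ mapping to $Z^+$, with reduced exceptional divisor $E_\pi$. Put $\Theta=t\pi_*^{-1}B+(1-\eps/2)E_\pi$, where we may assume $\eps$ rational. Then $(Y,\Theta)$ is $\eps/2$-lc, $\Theta$ is big, and
\begin{equation}\label{exc}
K_Y+\Theta-\pi^*(K_X+tB)-\tfrac\eps2E_\pi\quad\text{is effective and exceptional.}
\end{equation}
Let $(X_1,\Theta_1)$ be a good minimal model of $(Y,\Theta)$ over $Z^+$, and let $p\colon X_1\to Z$ be its relative ample model. The morphism $Z\to Z^+$ is birational, because $K_Y+\Theta$ has Iitaka dimension zero on the generic fibre over $Z^+$. Proposition~\ref{Birkar}(iii) gives a $\delta$-lc pair $(Z,\Delta)$ with $\Delta$ big and $K_{X_1}+\Theta_1\sim_\QQ p^*(K_Z+\Delta)$.

\claim{1}{A small $\QQ$-factorialization of $(Z,\Delta)$ is $\eta$-flat.}
The divisor $K_Z+\Delta$ is pseudo-effective. Given a nonconstant function on $Z$, take a test family on $X$ as in the definition of flatness. Its image in $Z^+$ satisfies (T2), and it satisfies (T1) by the choice of $Z^+$. It therefore lifts to a test family on every higher model of $Z^+$. A general member $C$ avoids $E_\pi$, so $(K_Y+\Theta)\cdot C=(K_X+tB)\cdot C\leq\eta$. A minimal model program does not increase the degree on a general member of a covering family. So $K_Z+\Delta$ has degree at most $\eta$ on the image of $C$.

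\medskip
By induction, we get a birational contraction $Z\rat Z'$ with $(Z',\Delta')$ $\delta'$-lc, and a very ample $A_Z$ on $Z'$ of bounded degree with $\deg_{A_Z}(K_{Z'}+\Delta')\leq r_1\eta$. Put $\eps_1=\min(\eps/2,\delta')$.

\claim{2}{There are a birational contraction $X_1\rat X'$ with $X'$ $\QQ$-factorial and a contraction $p'\colon X'\to Z'$, such that $(X',\Theta')$ is $\eps_1$-lc and $K_{X'}+\Theta'\sim_\QQ p'^*(K_{Z'}+\Delta')$. Here $\Theta'$ is the pushforward of $\Theta_1$.}
Let $W$ be a sufficiently high log resolution of $X_1$, with a morphism $q\colon W\to Z'$. Define $B_W$ by letting $K_W+B_W$ be the pullback of $K_{X_1}+\Theta_1$, plus that of $K_{Z'}+\Delta'$, minus that of $K_Z+\Delta$. The log discrepancies of divisors dominating $Z$ are unchanged. If $\ord_E$ restricts to $m\ord_P$, then
$$a(E,W,B_W)=a(E,X_1,\Theta_1)-m\,a(P,Z,\Delta)+m\,a(P,Z',\Delta')\geq\delta'.$$
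So all log discrepancies of $(W,B_W)$ are at least $\eps_1$.

Let $\mathcal E$ be the set of prime divisors of $W$ which are exceptional over $X_1$, or whose image in $Z'$ has codimension at least $2$. Outside $\mathcal E$, the divisor $B_W$ agrees with $\Theta_1$. Choose an effective $R$ with support $\mathcal E$ such that $B_W+R$ is a klt boundary containing all of $\mathcal E$ in its support. This boundary is big over $Z'$, and $K_W+B_W+R\sim_\QQ R$ over $Z'$. Let $X'$ be a good minimal model over $Z'$.

A function with poles only along $\mathcal E$ over an open subset of $Z'$ is regular on the generic fibre of $p$, so it comes from $Z'$. It has no pole on that open subset, since each prime divisor of $Z'$ is the image of a prime divisor of $X_1$. Thus $q_*\OO_W(lR)=\OO_{Z'}$ for all sufficiently divisible $l$. The pushforward of $R$ to $X'$ is semiample over $Z'$, so it must be zero. Hence $X'$ is a contraction of $X_1$, and $(X',\Theta')$ is crepant to $(W,B_W)$. The claim follows.

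\medskip
By Lemma~\ref{perturb}, $(2d+1)A_Z-(K_{Z'}+\Delta')$ is ample. Let $G$ be the pullback of a general member of $|A_Z|$, and apply Proposition~\ref{Birkar}(ii) to $(X',\Theta'+\frac12G)$. We obtain a very ample $A$ on $X'$ with $A^{\dim X}$ and $\deg_AG$ bounded. Since $K_{Z'}+\Delta'\leq r_1\eta A_Z$, we get $\deg_A(K_{X'}+\Theta')\leq r_2\eta$. (If $Z$ is a point, take $G=0$.)

If $r_2\eta<\eps/2$, then~\eqref{exc} shows that no component of $E_\pi$ survives on $X'$. So $X\rat X'$ is a birational contraction and $\Theta'=tB'$. Finally, $1-t\leq\eta$, so Lemma~\ref{perturb} shows that $(X',B')$ is $\eps_1/2$-lc and that $\deg_A(K_{X'}+B')\leq r\eta$.
\end{proof}

\begin{cor}\label{Picard}
For each $d$ there are $\eta_0>0$ and an integer $\rho_0$ with the following property. If $(W,B)$ is a $\frac12$-lc, $\eta_0$-flat pair with $W$ smooth projective of dimension at most $d$ and $B$ big, then its minimal models have Picard number at most $\rho_0$.
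\end{cor}
\begin{proof}
Let $(X',B')$ be given by Proposition~\ref{flat}, and let $(W',B_{W'})$ be a minimal model. The inequality $a(E,X',B')\leq a(E,W',B_{W'})$ holds for $E\in\Div(X')$, as these are divisors on $W$. Since $K_{W'}+B_{W'}$ is nef, the negativity lemma extends it to all $E$. So the prime divisors of $W'$ have log discrepancy at most $1$ for $(X',B')$. By~\cite[Corollary~1.4.3]{BCHM}, they all appear on a $\QQ$-factorial crepant model $X''\to X'$ with effective boundary. By Lemma~\ref{perturb} and Proposition~\ref{Birkar}(ii), $X''$ lies in a bounded family. Its Picard number is therefore bounded, and it is at least that of $W'$.
\end{proof}

\subsection{Roots of large order}

\begin{prop}\label{root}
Let $X$ be uniruled and $f\in\Bir(X)$. Suppose that $f=g^n$, where $n$ is large enough in terms of $f$. Then there is a $g$-invariant closed field $L\neq\KK$, with $\KK/L$ rationally connected, such that an extension of $g$ to $\bar L\KK$ permutes the prime divisors of some model $Y$ of $\bar L\KK/\bar L$.
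\end{prop}
\begin{proof}
Let $d=\dim X$, let $b,\eta_0,\rho_0$ be as in Lemma~\ref{test} and Corollary~\ref{Picard}, and put $J=\rho_0+1$. Fix a very ample divisor $H$ on a smooth model, and $c\geq1$ such that $f^{\pm1}H\leq cH$ as b-divisors. The b-divisors $H_i=g^iH$ are free and big, and satisfy $H_{i\pm n}\leq cH_i$. Set
$$N_j=\sum_{i\in\ZZ}\max(n+j-|i|,0)\,H_i\qquad(j\geq0).$$
Then $N_{j+1}-g^aN_j$ is semiample for $a\in\{-1,0,1\}$, and $N_1\geq(1+\frac1n)N_0$. For $j\leq n/2$ we also have
\begin{equation}\label{small}
N_j-N_0\leq j\sum_{|i|<3n/2}H_i\leq3cj\sum_{-n/2<i\leq n/2}H_i\leq\frac{6cj}{n}N_0.
\end{equation}
We take $n$ so large that $J+d\leq n/2$ and $6c(J+d)b/n\leq\eta_0$.

Let $L$ be maximal among the $g$-invariant closed fields $L\neq\KK$ with $\KK/L$ rationally connected. The MRC field of $\KK/k$ is one such field. Restrict the $N_j$ to the generic fibre over $L$; the relations above persist. Multiply them all by one positive rational number, so that $K+N_0$ is not pseudo-effective but $K+N_1$ is. Represent $N_0$ by a general $\frac12$-lc boundary, and run a minimal model program over $L$. It ends with a Mori fibre space $W_0\to Z_0$. Put $L_0=L(Z_0)$. The extension $\KK/L_0$ is rationally connected by~\cite{Zha}.

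\claim{1}{$\bigcap_{i=0}^dg^iL_0=L$.}
The partial intersections are closed, so they stabilize after at most $d$ steps, to a $g$-invariant field $L_\infty\supseteq L$. The MRC field of $\KK/L_\infty$ is $g$-invariant and contained in $L_0\neq\KK$. By maximality, it equals $L$.

\medskip
We now work over $\bar L$ and extend $g$. Let $W$ be a smooth model on which $N_0,\dots,N_J$ are defined and which dominates $g^iW_0$ for $0\leq i\leq d$.

\claim{2}{For a general $\frac12$-lc boundary $B\sim_\QQ N_J$, the pair $(W,B)$ is $\eta_0$-flat.}
Lemma~\ref{test} gives a test family in the fibres of $W_0\to Z_0$. Its general member $C$ avoids the exceptional divisors of any given model above $W_0$. Hence $N_0\cdot C<-K\cdot C\leq b$. For $0\leq i\leq d$ we have $g^{-i}N_J\leq N_{J+d}$, so~\eqref{small} yields
$$(K_W+N_J)\cdot g^iC\leq(K+N_{J+d})\cdot C\leq\frac{6c(J+d)}{n}\,b\leq\eta_0.$$
By Claim 1 and Galois descent, the fields $\bar L\,g^iL_0$ intersect in $\bar L$. So each nonconstant function is nonconstant on a general member of one of the families $g^iC$.

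\medskip
By Lemma~\ref{S} we have $\SSS(N_1)\subseteq\dots\subseteq\SSS(N_J)$. Each strict inclusion raises the Picard number of $Y(N_j)$, and that of $Y(N_J)$ is at most $\rho_0$ by Corollary~\ref{Picard}. So $\SSS(N_j)=\SSS(N_{j+1})$ for some $j$. Then $g^{\pm1}\SSS(N_j)\subseteq\SSS(N_{j+1})=\SSS(N_j)$, and we take $Y=Y(N_j)$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $S_\infty$ be as in Lemma~\ref{valuations}, and choose $X$ smooth and projective with $S_\infty\subseteq\Div(X)$. Let $\Cl_\infty$ be the free abelian group on $S_\infty$ modulo principal divisors. It is a quotient of the Picard group of $X$, so $\Hom(\Cl_\infty,\ZZ)$ is finitely generated. The roots act on this lattice. By Lemma~\ref{lattice}, some $f^e$ acts trivially on it.

Apply Proposition~\ref{root} to a root of large order, obtaining $L$ and $Y$.

\claim{1}{$f$ is bounded over $L$.}
As $Y$ is rationally connected, $\Cl(Y)$ is finitely generated. Let $\Pi\subseteq\Cl(Y)\otimes\QQ$ be the span of the $f$-periodic prime divisors. Replacing $e$ by a multiple, we may assume that $f^e$ is trivial on $\Pi$. Two commensurate invariant sets contain the same infinite orbits. So the non-periodic prime divisors of $Y$ are exactly the extensions to $\bar L\KK$ of the elements of $S_\infty$ that are trivial on $L$. This gives an $f$-equivariant homomorphism $\Cl_\infty\to(\Cl(Y)\otimes\QQ)/\Pi$, with finitely generated free image. By the choice of $e$, this image is fixed pointwise by $f^e$.

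Let $D$ be the class of the polar divisor on $Y$ of some $\varphi\in\KK$. Its image modulo $\Pi$ comes from $\Cl_\infty$, so $\theta=f^eD-D$ lies in $\Pi$. Hence the polar divisor of $f^{em}\varphi$ has class $D+m\theta$, for all $m\in\ZZ$. These classes have nonnegative degree, so $\theta$ has degree zero. Thus $h_L(f^{em}\varphi)$ is bounded.

\medskip
Let now $L^*$ be the intersection of all closed fields $L'$ such that $f$ is bounded over $L'$ and $\KK/L'$ is rationally connected. It is invariant under the centralizer of $f$, and $L^*\neq\KK$ by Claim 1. It is already a finite intersection, so $f$ is bounded over $L^*$ by Lemma~\ref{intersection}. The MRC field of $\KK/L^*$ is contained in every $L'$, so $\KK/L^*$ is rationally connected.
\end{proof}

\section{Proof of Theorem 2}

\subsection{Heuristic sketch}
By Theorem~\ref{1} and induction, $f$ is algebraic on the base of a fibration and bounded along its fibres. It then acts projectively on a vector space over the function field of the base. Its degrees are controlled by its displacement in the Bruhat--Tits buildings attached to the divisors of the base, and we must show that it is elliptic in each. The roots act on buildings of unbounded dimension, so Bridson's theorem gives no uniform gap. We obtain one from an Euler characteristic instead. It remains to choose bases whose divisors are permuted by the roots, which we do in two stages.

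\subsection{Invariant linear systems}
A \textbf{linear system} over $L$ is a nonzero finite-dimensional $L$-subspace $V\subset\KK$. It is \textbf{generating} if the ratios of its elements generate $\KK/L$. It is \textbf{$f$-invariant} if $f(V)=aV$ for some $a\in\KK^*$; then $a^{-1}f$ is a semilinear automorphism of $V$. The product $VV'$ is the span of the products of elements of $V$ and $V'$.

The following is a semilinear form of Weil's regularization; compare~\cite{CH}.

\begin{lemma}\label{linear}
If $\KK/L$ is rationally connected and $f$ is bounded over $L$, then there is an $f$-invariant generating linear system over $L$.
\end{lemma}
\begin{proof}
Fix a smooth model $Y$ of $\KK/L$ and a generating system $V_0$, and put $V_m=f^m(V_0)$. Up to multiplication by a function, $V_m$ is a unique system without fixed component on $Y$. These systems have bounded degree and $Y$ is rationally connected, so they lie in the spaces of sections of finitely many line bundles. We thus view the $V_m$ as $L$-points of a finite union of Grassmannians.

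Extend $f$ to $\bar L\KK$. Call a system $V$ over $\bar L$, without fixed component, a \emph{limit} if, for some infinite set of $m\geq0$, it contains $V_m$ and each of its proper subspaces contains only finitely many of these $V_m$. This notion does not depend on $Y$. Indeed, another model has only finitely many new prime divisors, and each of them is a fixed component of $V_m$ relative to $V$ for only finitely many of these $m$. So $f$ permutes the limits. The group $\Gal(\bar L/L)$ also permutes them.

Let $Z$ be the smallest Zariski closed set containing $V_m$ for all large $m$. The span of the subspaces parametrized by an irreducible component of $Z$ is a limit, as one sees by taking a subsequence of $(V_m)$ that is generic in that component. Every limit is contained in one of these spans. Hence the limits of maximal dimension form a nonempty finite set. Their product is generating, and is invariant under $f$ and the Galois group. It therefore descends to a system $V$ over $L$. The functions $a$ with $a\bar LV\subseteq\bar Lf(V)$ form a Galois-stable line, which meets $\KK^*$.
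\end{proof}

\subsection{Slopes}
Let $\hat L$ be complete for a discrete valuation $v$ with value group $\ZZ$. Let $\gamma$ be a bijection of a finite-dimensional $\hat L$-space $V$ which is semilinear for an automorphism of $\hat L$ preserving $v$. Write $v(w)$ for the least valuation of the coordinates of $w$ in a fixed basis. The slope decomposition (see~\cite[\S14.4]{Ked}) is the unique $\gamma$-stable decomposition $V=\bigoplus_{s\in\QQ}V_s$ such that
$$v(\gamma^mw)-v(w)-ms\quad\text{is bounded for $m\in\ZZ$ and $w\in V_s\setminus\{0\}$.}$$
The $s$ with $V_s\neq0$ are the \textbf{slopes}, and $V$ is \textbf{pure} if there is only one. The number $s\dim V_s$ is the valuation of a determinant, so it is an integer. Equivariant linear maps respect the decomposition, slopes add under tensor products, and the slopes of $\gamma^n$ are $n$ times those of $\gamma$. The largest difference of two slopes is a translation length in the building of $\mathrm{PGL}(V)$.

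Suppose that $\gamma\in\Aut(\KK)$ preserves a closed field $L$ and a discrete valuation $v$ of $L$. The slopes at $v$ of a $\gamma$-invariant system $V$ are those of $a^{-1}\gamma$ on $V\otimes_L\hat L$. Their differences do not depend on $a$. Since $\KK\otimes_L\hat L$ is a domain, the slopes of a product $VV'$ are exactly the sums of a slope of $V$ and a slope of $V'$.

\begin{lemma}\label{pure}
If some $\gamma$-invariant generating system $V$ is pure at $v$, then so is every $\gamma$-invariant system $V'$.
\end{lemma}
\begin{proof}
For large $j$, the space $V''=\{b\in\KK\mid bV'\subseteq V^j\}$ is a nonzero $\gamma$-invariant system. The product $V''V'$ is contained in $V^j$, so it is pure. Hence $V'$ is pure.
\end{proof}

Here is our substitute for Bridson's theorem. The use of $\chi(\OO)=1$ to bound denominators is in the spirit of~\cite{ELW}.

\begin{prop}\label{denominators}
Suppose that $\KK/L$ is rationally connected of transcendence degree $d$. Then the difference of two slopes of a $\gamma$-invariant system $V$ lies in $\frac1{d!}\ZZ$, whatever the dimension of $V$.
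\end{prop}
\begin{proof}
Extend scalars to $\hat L$. The domain $R=\bigoplus_{j\geq0}V^j$ carries an action of $\gamma$, and is graded by $\ZZ\times\QQ$, by degree and slope. Write $s(\lambda)$ for the second coordinate of $\lambda\in\ZZ\times\QQ$. Let $Q=\bigoplus Q_\lambda$ be the ring of fractions of homogeneous elements of $R$. Each nonzero $Q_\lambda$ is a line over the field $Q_0$, and $Q_0$ is a subfield of the function field of the fibre over $\hat L$.

Let $s_1\neq s_2$ be slopes of $V$, and put $\tau=s_1-s_2$. A nonzero element of $Q_{(0,\tau)}$ is transcendental over $Q_0$. So $Q_0$ is the function field of a rationally connected $\hat L$-variety of dimension at most $d-1$.

\claim{1}{A nonzero finite-dimensional $\gamma$-stable subspace $U\subset Q_\lambda$ is pure of slope $s(\lambda)$.}
For some $\mu$, the space $\{b\in R_\mu\mid bU\subseteq R_{\lambda+\mu}\}$ is nonzero. It is $\gamma$-stable of slope $s(\mu)$, and its product with $U$ has slope $s(\lambda+\mu)$.

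\medskip
Choose $\mu$ such that the ratios of elements of $R_\mu$ generate $Q_0$. The three spaces $R_\mu$, $V_{s_1}$, $V_{s_2}$ define a birational embedding of this variety in a product of projective spaces. On the closure of the image, $\gamma$ acts by a semilinear automorphism. This action lifts to the functorial resolution $E$ of the closure~\cite[Theorem~3.36]{Kol2}. Each of the three spaces generates a $\gamma$-stable invertible subsheaf of the corresponding constant sheaf $Q_\lambda$ on $E$. The quotient of the last two is a $\gamma$-stable invertible sheaf $\mathcal N\subset Q_{(0,\tau)}$. A high power of the product of all three, twisted by an invariant exceptional divisor, is a $\gamma$-stable ample sheaf $\mathcal A\subset Q_\alpha$ for some $\alpha$.

Fix $p\in\ZZ$. By Claim 1, $H^0(E,\mathcal N^p\otimes\mathcal A^q)$ is pure of slope $p\tau+qs(\alpha)$. So for all large $q$,
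$$\big(p\tau+qs(\alpha)\big)\,\chi(E,\mathcal N^p\otimes\mathcal A^q)\in\ZZ.$$
A polynomial that is integral at all large integers is integral at $0$. Hence $p\mapsto\tau p\,\chi(E,\mathcal N^p)$ is an integer-valued polynomial of degree at most $d$. Its linear coefficient is $\tau\chi(E,\OO_E)=\tau$, so $d!\,\tau\in\ZZ$.
\end{proof}

\subsection{From the base to the total space}

\begin{prop}\label{extension}
Let $f$ be highly divisible, and let $F\subseteq L$ be closed fields invariant under the roots. Assume that:
\begin{enumerate}[(i)]
\item $\KK/L$ is rationally connected and $f$ is bounded over $L$;
\item the restriction of $f$ to $L$ is bounded over $F$;
\item the roots permute the prime divisors of some model $Y$ of $L/F$.
\end{enumerate}
Then $f$ is bounded over $F$.
\end{prop}
\begin{proof}
Let $V$ be given by Lemma~\ref{linear}, with basis $e_1,\dots,e_r$. Write $f^m(e_i)=a_m\sum_jA_{m,ij}e_j$, with $a_m\in\KK^*$ and $A_m\in\GL_r(L)$. For $P\in\Div(Y)$ and $A\in\GL_r(L)$, put
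$$\delta_P(A)=-\min_{i,j}\ord_P(A_{ij})-\min_{i,j}\ord_P((A^{-1})_{ij}).$$
This is the displacement of the standard vertex in the building at $P$. It is nonnegative, subadditive, invariant under scalars, and zero for almost all $P$. Since $A_{m+1}$ is proportional to $f(A_m)A_1$, we have
\begin{equation}\label{cocycle}
\delta_P(A_m)\leq\sum_{j=0}^{m-1}\delta_{f^{-j}P}(A_1)\qquad(m\geq1).
\end{equation}

\claim{1}{There is a finite set $\Sigma\subseteq\Div(Y)$ such that $\delta_P(A_m)=0$ whenever $P\notin\Sigma\cup f^m\Sigma$.}
The basis $(e_i)$ embeds $\KK/F$ birationally in $Y\times\PP^{r-1}$. For almost all $P$, the fibre of the closed image over the generic point of $P$ is geometrically integral and lies in no hyperplane. It defines a divisorial valuation $u_P$ of $\KK$ such that
$$u_P\Big(\sum c_ie_i\Big)=\min_i\ord_P(c_i)+u_P(e_1)\qquad(c_i\in L).$$
Let $S$ be as in Lemma~\ref{valuations}. Outside a finite set $\Sigma$, the valuation $u_P$ is the only element of $S$ above $P$. If neither $P$ nor $f^{-m}P$ lies in $\Sigma$, then $f^m$ carries $u_{f^{-m}P}$ to $u_P$, because $S$ is invariant. The displayed formula then holds for both bases $(e_i)$ and $(f^me_i)$, which means that $\delta_P(A_m)=0$.

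\medskip
Passing to a power, we assume that the periodic elements of $\Sigma$ are fixed by $f$.

\claim{2}{$V$ is pure at every divisor $P$ fixed by $f$.}
Let $\Sigma_0$ be the set of fixed divisors at which $V$ is not pure. It is contained in $\Sigma$ by Claim 1. Every root $g_n$ permutes $\Sigma_0$, by Lemma~\ref{pure} applied to $V$ and $g_n(V)$. Passing to a power again, we may assume that the roots fix each element of $\Sigma_0$.

Suppose that $P\in\Sigma_0$, and let $\tau\neq0$ be a difference of two slopes of $V$ at $P$. The system $V\cdot g_n(V)\cdots g_n^{n-1}(V)$ is $g_n$-invariant. It is the product of $V$ and another $f$-invariant system, so two of its slopes for $f$ differ by $\tau$. Hence two of its slopes for $g_n$ differ by $\tau/n$. Proposition~\ref{denominators} gives $d!\,\tau/n\in\ZZ$ for infinitely many $n$, where $d$ is the transcendence degree of $\KK/L$. This is absurd.

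\claim{3}{The sum $\sum_P\delta_P(A_m)\deg P$ is bounded for $m\geq1$.}
By Claim 1, only the at most $2|\Sigma|$ divisors in $\Sigma\cup f^m\Sigma$ contribute. Their degrees are bounded by (ii), since $f^mP$ is a pole of $f^m\psi$ if $P$ is a pole of $\psi$. If $P$ is not periodic, then $\delta_P(A_m)\leq\sum_{P'}\delta_{P'}(A_1)$ by~\eqref{cocycle}. If $P$ is periodic, it is fixed, and $\delta_P(A_m)$ is bounded by Claim 2.

\medskip
Scale $A_m$ so that one entry equals $1$. Principal divisors have degree zero, so we have $\sum_P\min_{i,j}\ord_P((A_m^{-1})_{ij})\deg P\leq0$. Claim 3 therefore bounds the heights over $F$ of the entries of $A_m$, and hence those of the functions $f^m(e_i/e_1)$. The same argument applies to $f^{-1}$. The $e_i/e_1$ generate $\KK$ over $L$, so (ii) completes the proof.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem 2]
We argue by induction on $\dim X$. Claims 1 and 2 concern the case where $X$ is uniruled. Let then $L\neq\KK$ be given by Theorem~\ref{1}. The roots preserve $L$, so $f|_L$ is algebraic by induction. Passing to a power, we assume that the closure $T$ of $\langle f|_L\rangle$ is connected. The field $F=L^T$ is closed, fixed pointwise by $f$, and invariant under the roots.

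\claim{1}{$f$ is bounded over $F$.}
By Rosenlicht's theorem~\cite{Ros} and the commutativity of $T$, the field $L$ is the function field of a torsor $O$ under a quotient $T'$ of $T_F$. The maximal connected linear subgroup of $T'$ is the product of a split torus $\mathbb G_m^r$ and a vector group $U$. The roots centralize $T$. So they act on $O$ by semilinear automorphisms, fix the characters of $\mathbb G_m^r$, and act semilinearly on $U$. They therefore extend to the smooth projective compactification
$$Y=O\times^{\mathbb G_m^r\times U}\big((\PP^1)^r\times\PP(U\oplus F)\big).$$
Proposition~\ref{extension} now applies.

\claim{2}{After passing to a power, $f$ is bounded over a closed field $F_1$ that is fixed pointwise by all the roots.}
Extend $f$ linearly to $\bar F\KK$, and choose extensions of the roots. By Claim 1, the closure of $\langle f\rangle$ is a commutative algebraic group $G$ over $\bar F$, which we may assume connected. The roots and $\Gal(\bar F/F)$ act on $G$ by semilinear group automorphisms fixing $f$. Write the maximal connected linear subgroup of $G$ as $T_0\times U_0$, with $T_0$ a torus and $U_0$ a vector group. Let $\pi\colon G\to A$ be the abelian quotient.

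The Galois group acts on the lattice $\Lambda=\Hom(T_0,\mathbb G_m)\oplus\NS(A)$ through a finite group. The $n$-th power of the extension of $g_n$ acts on $G$ as a Galois element, so $g_n$ has finite order on $\Lambda$. By Lemma~\ref{lattice}, there is an $e$ such that all $g_n^e$ act trivially on $\Lambda$. Let $\Gamma$ be generated by the $g_n^e$ and the Galois group, and put $F_0=\bar F^\Gamma\subseteq F$.

As $\Gamma$ has finite image in $\Aut(\Lambda)$, it preserves a finite symmetric generating set $\Xi\ni0$ of characters of $T_0$. It also preserves the numerical class of a symmetric ample line bundle on $A$, and hence the isomorphism class of its square $\mathcal A$. Let $\mathcal E\subset\pi_*\OO_G$ be spanned by the $T_0$-eigenfunctions with weight in $\Xi$ and degree at most $1$ along $U_0$. This coherent sheaf generates $\pi_*\OO_G$ as an algebra. So for large $l$, the space $H^0(A,\mathcal E\otimes\mathcal A^l)$ embeds $G$ equivariantly in a projective space on which $\Gamma$ acts semilinearly.

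The points $f^m$ are fixed by $\Gamma$ and dense in $G$, so some of them form a projective frame. In the resulting coordinates, $\Gamma$ acts only through its action on $\bar F$. Hence $G$, its group law and the point $f$ are defined over $F_0$; call this form $G_0$. The birational action of $G$ is Galois-equivariant, so it descends to $F$. It may thus be viewed as a birational action of $G_0$ on $\KK/F_0$, in which $f\in G_0(F_0)$. For $\varphi\in\KK$, the functions $f^m\varphi$ are then specializations of a single rational function on the product of $G_0$ and a model of $\KK/F_0$. They have bounded height over the algebraic closure $F_1$ of $F_0$ in $\KK$. Finally, $F_1/F_0$ is finite, so a fixed power of each $g_n^e$ is trivial on $F_1$.

\medskip
If $X$ is not uniruled, put $F_1=k$. In either case, let $L_1$ be the MRC field of $\KK/F_1$. It is invariant under the roots.

\claim{3}{The roots permute the prime divisors of some model $Y_1$ of $L_1/k$.}
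Let $q\colon W\to Z$ be a morphism between smooth models of $L_1/k$ and $F_1/k$. Its general fibre is not uniruled, so $K_W$ is pseudo-effective over $Z$ by~\cite{BDPP}. Put $N=(2\dim W+1)q^*A_Z$, with $A_Z$ very ample. For every ample $\QQ$-divisor $H$, the cone theorem shows that $K_W+H+N$ becomes nef on a minimal model of $K_W+H$ over $Z$. Hence $K_W+N$ is pseudo-effective. The roots fix $F_1$ pointwise, so they fix the b-divisor $N$. By Lemma~\ref{S}, we may take $Y_1=Y(N)$.

\medskip
If $L_1=\KK$, the roots act on the lattice $\Hom(\Cl(Y_1),\ZZ)$. By Lemma~\ref{lattice}, a power of $f$ preserves the degree of every divisor on $Y_1$, so $f$ is bounded over $k$.

If $L_1\neq\KK$, then $X$ is uniruled. By Claim 2, $f$ is bounded over $F_1$, hence over $L_1$. By induction, $f|_{L_1}$ is algebraic. Proposition~\ref{extension}, applied to $k\subseteq L_1$ and $Y_1$, shows that $f$ is bounded over $k$.
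\end{proof}

\section{Proof of Theorems 3 and 4}

\begin{proof}[Proof of Theorem 3]
An algebraic element of $\mathcal G$ has a power in a connected commutative algebraic subgroup of $\mathcal G$, and such a group is divisible. Conversely, if a power of $f$ is divisible, then $f$ is bounded over $k$ by Theorem~\ref{2}. This proves (1) for $\Bir(X)$.

Suppose that $X$ is affine and $f\in\Aut(X)$. For $\varphi\in\OO(X)$, the functions $f^m\varphi$ have poles of bounded order along the boundary of a normal compactification of the normalization of $X$. So they span a finite-dimensional space. Thus $f$ preserves a finite-dimensional space $V$ generating $\OO(X)$, and the closure of $\langle f\rangle$ in $\GL(V)$ acts regularly on $X$. This completes the proof of (1). Assertion (2) follows, since homomorphisms preserve divisibility.
\end{proof}

\begin{proof}[Proof of Theorem 4]
As in~\cite{CM}, let $Q$ be the closure of the subgroup generated by an element $x\in G$. It is Abelian, and its identity component $Q^0$ is divisible~\cite{Myc}. The quotient $Q/Q^0$ is procyclic, so it is the product of a pro-$2$ group and a group of odd supernatural order. Write $x=x_1x_2$ in $Q$, with $x_1$ and $x_2$ projecting to these two factors. Then $x_1$ is $3^j$-divisible and $x_2$ is $2^j$-divisible for all $j$, first modulo $Q^0$ and hence in $Q$.

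By Theorem~\ref{2}, both $\rho(x_1)$ and $\rho(x_2)$ are algebraic. They commute, and the degree is submultiplicative up to a constant factor. So the iterates $\rho(x)^m=\rho(x_1)^m\rho(x_2)^m$ have bounded degree.
\end{proof}

\end{document}
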